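\documentclass[reqno,12pt]{amsart}
\usepackage{times,natbib,amsmath,amssymb,amsthm}
\def\P{\mathbb P}
\def\Z{\mathbb Z}
\DeclareMathOperator{\re}{Re}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\sloppy

\title[Baseline boundaries of variable order]{Minimax estimation of a baseline boundary when the order of take-off is unknown and variable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how accurately one can locate the boundary of the region on which a regression function is at its baseline. The dimension is arbitrary, and the order at which the function takes off is unknown and may change along the boundary. The exponent of the minimax rate is given by the probability that planar Brownian motion leaves a strip on the left without touching the set of admissible orders. The exponents of Raimondo and Neumann arise as a limiting and a special case, in which this is a gambler's ruin probability. If the order is H\"older continuous, we attain the minimax rate without logarithmic loss, with a normal approximation and honest confidence intervals of optimal length. If the order varies arbitrarily, the rate is polynomially slower and its exponent is an explicit arccosine. In that case no amount of smoothness brings the rate close to the parametric one.
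\end{abstract}

\maketitle

\section{Introduction}

Many experiments record a response that stays at a baseline until a stimulus passes a critical level. The minimum effective dose of a drug is the standard example. When subjects differ in their characteristics, or several agents are combined, the critical level becomes a surface, the boundary of a baseline region. The response need not take off in the same way all along this surface. It may rise linearly for some subjects and much more slowly for others.

Formally, let $x$ be the dose and $u$ a vector of $k\ge0$ further covariates. The leading case of our model is the regression function
\begin{equation}\label{cusp}
\mu(u,x)=\tau(u)+c_u\{x-d(u)\}\,\{x-d(u)\}_+^{q(u)} .
\end{equation}
Here the threshold $d$ has smoothness $\alpha$, and each amplitude $c_u(\cdot)$ is positive and has smoothness $s$. The baseline $\tau$, the amplitudes and the orders $q(u)$ are unknown. We wish to estimate $d$ from $N$ noisy observations.

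For $k=0$, \citet{MSBM} obtained a consistent estimator by fitting a stump to $p$-values. They closed with three questions. The first was how to construct confidence intervals. The second concerned the best rate for a cusp of order $p$, for which \citet{R98} had given $N^{-1/(2p+1)}$ and \citet{N97}, in a deconvolution model, $N^{-2/(2p+3)}$. The third was how to treat several covariates, where the order can differ between boundary points and there is no fixed derivative in which to seek a jump.

In one dimension the problem is well understood if the order is \emph{known}. \citet{GTZ06} located the zero crossing of a kernel statistic and proved that the rate $N^{-(s+1)/(2p+2s+1)}$, which is Neumann's when $s=1$, is optimal in a white noise model with $p>1/2$. \citet{BH19} obtained asymptotic normality and honest confidence sets for a jump in a given derivative. \citet{MBS13} derived a limit law and intervals for the $p$-value estimator at the rate $N^{-1/(2p+1)}$. An unknown order is treated in a parametric model by \citet{DJ15}. Nonparametric methods that do not need the order include those of \citet{VD15} and \citet{HNS26}; the best rate in the latter paper is $N^{-1/(2p+1)}$, up to logarithms. In several dimensions, the classical theory of edges and level sets \citep{KT93,T97} uses only the speed of growth at the boundary and leads to the exponent $1/(2p+1+k/\alpha)$. The rate $N^{-2/(4p+3)}$ of \citet{MBW13} for planar convex baseline regions is of this type.

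This paper answers the three questions together. Suppose that near the point of interest the response is built from powers with exponents in a compact set $p+A$, where $p$ is the lowest order, plus a remainder of order $p+s$. We show that the minimax exponent is
\begin{equation}\label{rate}
r(p)=\Big\{\frac{2}{\theta(p)}+\frac{k}{\alpha}\Big\}^{-1},
\end{equation}
where $\theta(p)$ is \emph{the probability that planar Brownian motion started at $p-1$ reaches the line $\re z=-1/2$ before it meets $p+A$ or the line $\re z=p+s$}. Our estimators do not use $p$. If $q$ in \eqref{cusp} is H\"older continuous, the rate is exactly $N^{-r(p)}$, with $1/r(p)=(2p+2s+1)/(s+1)+k/\alpha$, and intervals can be based on normal quantiles. If $q$ is only measurable, the exponent is strictly smaller and is given by an arccosine. Both exponents exceed the classical $1/(2p+1+k/\alpha)$.

The reason for \eqref{rate} is as follows. Moving the threshold by $\delta$ adds about $p\delta t^{p-1}$ to the profile $t^p$. To detect this, a weight function $K$ must respond to $t^{p-1}$ and almost annihilate every admissible power. Its Mellin transform $\int K(t)t^z\,dt$ is analytic for $\re z>-1/2$, and the variance controls its size at the edge of this half-plane. Threshold estimation is thus dual to a problem of analytic continuation. That harmonic measure governs such continuation is classical; see \citet{T20}, and \citet{BG24} for the related extrapolation of completely monotone functions. Duality between two-point bounds and linear estimators goes back to \citet{DL91}, and \citet{PW19} combine it with complex analysis in other problems. The idea of a zero crossing is taken from \citet{GTZ06}.

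\section{Formulation and Methodology}

\subsection{Problem Formulation}

We observe $N$ independent copies of $(U,X,Y)$, with $U\in[-1,1]^k$, $X\in[0,1]$ and
\[
Y=\tau(U)+g_U\{X-d(U)\}+\xi .
\]
The profile $g_u(t)$ vanishes for $t\le0$. For $0<t\le1$ it is positive and
\begin{equation}\label{model}
g_u(t)=t^{p(u)}\Big\{\int_A t^a\,\nu_u(da)+R_u(t)\Big\},\qquad |R_u(t)|\le Mt^s .
\end{equation}
Here $s>0$, and $A\subset[0,s]$ is a compact set that contains $0$ and contains $a-1$ whenever it contains some $a\ge1$. The target is $d^0=d(0)$. We write $|u|$ for the maximum norm. If $k=0$, all reference to $u$ is dropped.

Fix $\alpha>0$, bounds $1/2<p_-\le p_+<\infty$, a function $\chi$ with values in $(0,1/16]$, and a constant $M\ge2$ that is sufficiently large in terms of $k,\alpha,s,p_+$. We assume the following.
\begin{enumerate}
\item[(a)] The density $f_U$ of $U$ and the density $f(x\mid u)$ of $X$ given $U$ lie between $1/M$ and $M$. The latter is known, as in a designed experiment. Also $|\tau|\le M$ and, given $(U,X)$, we have $E\xi=0$, $E\xi^2\ge1/M$ and $E\exp(|\xi|/M)\le2$.
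\item[(b)] The function $d$ has values in $[1/3,2/3]$ and H\"older norm of order $\alpha$ at most $M$. The function $p(\cdot)$ has values in $[p_-,p_+]$, and $|p(u)-p(0)|\le M|u|^{1/M}$.
\item[(c)] Each $\nu_u$ is a signed measure of total variation at most $M$, nonnegative on $[0,1/M]$, and
\[
\int_{[-1,1]^k}\nu_{wv}([0,a])\,dv\ge\chi(a)\qquad(0<a\le1/M,\ 0<w\le1).
\]
\end{enumerate}
Let $\mathcal P_p$ be the set of these laws with $p(0)=p$. Condition (c) says that orders close to $p$ are really present near the origin. Some such condition is needed, since uniform consistency is impossible over all profiles \citep{MSBM}. The dependence of $\tau$, $\nu_u$ and $R_u$ on $u$ is only required to be measurable. Procedures may use the constants of the class, but not $p$.

\begin{remark}\label{examples}
Taylor expansion of $c_u$ puts \eqref{cusp} in the form \eqref{model} when the $c_u$ are uniformly positive and bounded in the H\"older norm of order $s$. If $q$ is H\"older continuous, take $p(u)=q(u)$ and $A=\Z\cap[0,s]$. If $q\ge p$ is only measurable, and for each $a>0$ the set $\{q\le p+a\}$ fills a fixed fraction of every cube centred at $0$, take $p(u)\equiv p$ and $A=[0,s]$. The choice $A=[0,s]$ also covers the mean response of a population whose members share a threshold but have different, unobserved orders.
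\end{remark}

\subsection{The Exponent}

Let $\theta(p)$ and $r(p)$ be as in \eqref{rate}. Put $P=p+1/2$ and $B=p+s+1/2$.

\begin{prop}\label{values}
We have $1/P<\theta(p)\le(s+1)/B$. Equality holds if and only if $A$ has logarithmic capacity zero, and in particular if $A$ is finite. If $A=[0,s]$, then
\begin{equation}\label{arccos}
\theta(p)=\frac2\pi\arccos\left[\frac{\sin\{\pi(P-1)/(2B)\}}{\sin\{\pi P/(2B)\}}\right].
\end{equation}
\end{prop}

\subsection{General Sets of Orders (Method 1)}

Let $\psi(v)$ be the vector of monomials in $v$ of degree less than $\alpha$. For a function $K$, a polynomial $\pi$ and a window size $w$, define
\[
S(K,\pi,w)=\frac1{Nw^k}\sum_{i:|U_i|\le w}\psi(U_i/w)\,K\{X_i-\pi(U_i)\}\frac{Y_i}{f(X_i\mid U_i)} .
\]
We look for a polynomial at which $S$ almost vanishes. The sharpest kernels respond linearly to an error in $\pi$ only over a short range, so we approach them through finitely many cruder ones.

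\emph{Pilot estimates.} Let $\ell$ be a negative power of $N$ and $w_0=\ell^{2/\min(\alpha,1)}$, with the power so close to zero that $w_0^k\ell\ge N^{-1/4}$ and $\ell^{p_++1}\ge N^{-1/4}$. For $x\in\ell\Z\cap[0,1-\ell]$, put
\[
\hat m(x)=\frac1{Nw_0^k}\sum_{i:|U_i|\le w_0}\Big\{\frac{1(x<X_i\le x+\ell)}{\ell}-4\cdot1(X_i\le1/4)\Big\}\frac{Y_i}{f(X_i\mid U_i)} .
\]
Let $\tilde d$ be the first $x$ with $\hat m(x)>N^{-1/4}$. Let $\tilde p$ be the projection of $\log\hat m(\tilde d+4\ell)/\log\ell$ on $[p_-,p_+]$.

\emph{Choice of kernels.} Fix $0<\eta<\kappa/8$, with $\kappa$ from Lemma \ref{exponent} of the Appendix. For each nominal order $p_0$, Lemma \ref{kernel} supplies kernels $K_\varepsilon$ that work for all orders within $\gamma=\gamma(p_0)$ of $p_0$. Decrease $\gamma$ so that
\begin{equation}\label{close}
|\theta(p)-\theta(p_0)|\le\eta,\qquad|r(p)-r(p_0)|\le\eta\,r(p_0)/2\qquad(|p-p_0|\le\gamma).
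\end{equation}
Fix a finite cover of $[p_-,p_+]$ by intervals $(p_0-\gamma/4,p_0+\gamma/4)$, and select one that contains $\tilde p$. Write $\theta=\theta(p_0)$. Take fixed numbers
\[
0<e_0<\dots<e_n=\frac{1-\eta}{2+k\theta/\alpha},\qquad e_j/e_{j-1}\le1+\kappa/2,
\]
with $e_0$ sufficiently small. Put $\varepsilon_j=N^{-e_j}$, $\rho_j=\varepsilon_j^{\theta-3\eta}$ and $w=\varepsilon_n^{\theta/\alpha}$.

\emph{Refinement.} Let $\|\cdot\|_w$ be the supremum norm over $|u|\le w$. Let $\Pi$ consist of the polynomials $b^T\psi(u/w)$ with coefficients in $N^{-1}\Z$ and values in $[1/4,3/4]$ on this window. Start from $\pi_0\equiv\tilde d$. For $j=1,\dots,n$, let $\pi_j$ minimize $|S(K_{\varepsilon_j},\pi,w)|$ over those $\pi\in\Pi$ with $\|\pi-\pi_{j-1}\|_w\le2\rho_{j-1}$. Set $\hat d_1=\pi_n(0)$. Here and below, a statistic that is undefined is given an arbitrary value.

\begin{theorem}\label{upper}
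For every $0<\eta<\kappa/8$ there is $c>0$ such that, for all large $N$, all $p\in[p_-,p_+]$ and all laws in $\mathcal P_p$,
\[
\P\big\{|\hat d_1-d^0|\le\rho_n\le N^{-r(p)+3\eta}\big\}\ge1-\exp(-N^c).
\]
\end{theorem}

In particular $\hat d_1\pm\rho_n$ is an honest confidence interval whose length adapts to the unknown order.

\subsection{H\"older Continuous Order (Method 2)}

When $A\subset\Z$, one Newton step removes the factor $N^{3\eta}$. For convenience suppose that there are $2N$ observations. From the first half compute $\pi=\pi_n$ as above, and let $\check p$ be the projection on $[p_-,p_+]$ of
\[
\log_2\{\hat m(\tilde d+2\ell')/\hat m(\tilde d+\ell')\},\qquad\ell'=\ell\lceil\ell^{-1/2}\rceil .
\]
Fix $\lambda\in(0,1]$. Put $a_N=\lambda N^{-r(\check p)}$ and $h=a_N^{1/(s+1)}$, and now take $w=a_N^{1/\alpha}$.

Let $H$ be a smooth odd function, supported in $1\le|t|\le2$, such that
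\[
\int_1^2H(t)t^{\check p-1}dt=1,\qquad\int_1^2H(t)t^{\check p+a}(\log t)^j\,dt=0\quad(a\in A,\ 0\le j\le j_0).
\]
The logarithms protect against the error in $\check p$ and the variation of $p(u)$. On $[1,2]$ we take $H$ to be a fixed nonnegative bump times a linear combination of the displayed test functions. These are linearly independent, so $H$ exists and depends continuously on $\check p$.

Sums now run over the observations in the second half with $|U_i|\le w$. With $\psi_i=\psi(U_i/w)$, $t_i=\{X_i-\pi(U_i)\}/h$ and $f_i=f(X_i\mid U_i)$, define
\[
\zeta_i=\frac{\psi_iH(t_i)Y_i}{Nw^kh\,f_i},\qquad T=-\sum_i\frac{\psi_i\psi_i^TH'(t_i)Y_i}{Nw^kh^2f_i},
\]
\[
\hat d_2=\pi(0)-\sum_i\psi(0)^TT^{-1}\zeta_i,\qquad\hat v^2=\sum_i\{\psi(0)^TT^{-1}\zeta_i\}^2 .
\]

\begin{theorem}\label{normal}
Let $A\subset\Z$, so that $1/r(p)=(2p+2s+1)/(s+1)+k/\alpha$. Take $\eta$ sufficiently small and $j_0$ sufficiently large. For each fixed $\lambda$, both $\hat d_2-d^0$ and $\hat v$ are $O_\P(N^{-r(p)})$, uniformly over $p$ and $\mathcal P_p$. Moreover, with $C$ independent of $\lambda$,
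\[
\limsup_{N\to\infty}\ \sup_{p}\sup_{\mathcal P_p}\sup_x\big|\P\{(\hat d_2-d^0)/\hat v\le x\}-\Phi(x)\big|\le C\lambda .
\]
\end{theorem}

Thus, if $C\lambda\le\beta/4$, the interval $\hat d_2\pm\Phi^{-1}(1-\beta/4)\,\hat v$ has uniform asymptotic coverage at least $1-\beta$ and length $O_\P(N^{-r(p)})$. Letting $\lambda$ tend to zero sufficiently slowly gives an exactly standard normal limit.

\subsection{Optimality}

\begin{theorem}\label{lower}
For every admissible $A$, every $p\in[p_-,p_+]$ and every $\beta\in(0,1/3)$, there is $c>0$ such that, for all $N$,
\[
\inf_{\hat d}\sup_{\mathcal P_p}\P\{|\hat d-d^0|\ge cN^{-r(p)}\}\ge1/2-\beta .
\]
Any interval with coverage at least $1-\beta$ over $\mathcal P_p$ has, under some law in $\mathcal P_p$, length at least $cN^{-r(p)}$ with probability at least $1-3\beta$. Both statements remain true in each of the following subclasses, with uniform design and known constant baseline:
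\begin{enumerate}
\item[(i)] the errors are standard normal, $p(u)\equiv p$ and all $\nu_u$ are nonnegative;
\item[(ii)] $k\ge1$, the responses are binary, and $\mu$ has the form \eqref{cusp} with $q(u)\in p+A$, $c_u\ge1/16$ and the $c_u$ bounded in the H\"older norm of order $s$.
\end{enumerate}
\end{theorem}

Hence $r(p)$ is the minimax exponent for every $A$, for estimation and for confidence intervals, whether or not $p$ is known. For $A\subset\Z$ the bounds match up to constants. By part (ii), the exponent \eqref{arccos} is already forced when every covariate value has a single order and a smooth amplitude.

\section{Examples and Extensions}

\subsection{The Cost of an Irregular Order}

Table \ref{tab} gives $r(p)$ for $k=0$. For other $k$, add $k/\alpha$ to the reciprocal of an entry. Raimondo's exponent is the common limit as $s\downarrow0$, and Neumann's corresponds to $A=\{0,1\}$ and $s=1$. As $s\to\infty$, the exponent for finite $A$ tends to $1/2$. For $A=[0,s]$ it increases only to
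\[
\frac1\pi\arccos\frac{2p-1}{2p+1}=\frac2\pi\arctan\{(2p)^{-1/2}\}.
\]
For a linear take-off this is below $2/5$. Admitting arbitrary higher orders therefore puts Neumann's rate out of reach for every $s$, although all the added components are smoother than the leading one.

\begin{table}[ht]
\caption{The minimax exponent $r(p)$ for $k=0$. In each pair the first entry is for $A=\Z\cap[0,s]$ and the second for $A=[0,s]$.}\label{tab}
\centering
\begin{tabular}{|c||c|c|c|c|}
\hline
$p$ & $s\downarrow0$ & $s=1$ & $s=2$ & $s\to\infty$\\
\hline\hline
1 & 0.333 & 0.400, 0.375 & 0.429, 0.384 & 0.500, 0.392\\
2 & 0.200 & 0.286, 0.257 & 0.333, 0.274 & 0.500, 0.295\\
3 & 0.143 & 0.222, 0.197 & 0.273, 0.216 & 0.500, 0.247\\
\hline
\end{tabular}
\end{table}

\subsection{Extensions}

\emph{(i) The whole boundary.} Suppose that (b) and (c) hold for small windows around every point of a compact subset of $(-1,1)^k$. Apply Method 1 on a net of mesh $N^{-1/\min(\alpha,1)}$ in this set, and interpolate by the nearest point. A union bound in Theorem \ref{upper} gives error at most $N^{-r\{p(u)\}+4\eta}$ at all these $u$ simultaneously, with probability tending to one.

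\emph{(ii) Unknown dose density.} Suppose that $X$ is independent of $U$, with an unknown density between $1/M$ and $M$. Cut $[0,1]$ into $\lceil N^{3/4}\rceil$ equal cells. Draw $\lfloor N/(2M)\rfloor$ uniform doses, and attach to each the pair $(U,Y)$ of the next unused observation in its cell. By Chernoff's bound, outside an event of probability $\exp(-N^c)$ this agrees with an independent sample having uniform doses. Its regression function is a weighted cell average of the original one. Each power in \eqref{model} has a square integrable derivative, so this average has the form \eqref{model} up to a term of $L_2(dx)$ norm $O(N^{-3/4})$. The resulting bias in $S$ is $O(\|K\|_2N^{-3/4})$, which is negligible against every stochastic error in the proofs. Theorems \ref{upper} and \ref{normal} therefore remain valid.

\emph{(iii) Unknown $s$.} For either choice of $A$ in Remark \ref{examples}, a law with remainder index $s$ also belongs to the class with any smaller index, once $M$ is doubled. Compute the intervals of Theorem \ref{upper} for a finite grid $s_1<s_2<\cdots$. Following \citet{L90}, intersect them in this order for as long as the intersection is nonempty, and report any point of it. With high probability all intervals with $s_i\le s$ contain $d^0$, and the reported point then lies in each of them. Since $r$ is continuous in $s$, a fine grid on a compact range loses arbitrarily little in the exponent.

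\section{Concluding Discussion}

Ignorance of the order does not affect the minimax exponent, and neither does H\"older continuous variation of the order along the boundary. The exponent falls precisely when the orders that can coexist near a boundary point form a set of positive capacity.

For general $A$ we have found the exponent, but not any subpolynomial factor in the rate. Method 1 is designed to attain this exponent, and its finite sample behaviour has not been studied. We have taken $\alpha$ as known, the errors as independent and $p>1/2$, which includes every integer order. Finally, the class places no smoothness on the amplitude as a function of $u$. Such smoothness may improve the rate when the boundary is rough.

\appendix
\section*{Appendix}
\subsection*{Proofs}

Constants $c,C>0$ may change from line to line. They depend only on the constants of the class and, once it has been fixed, on $\eta$. All statements for large $N$ are uniform over $p$ and $\mathcal P_p$.

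We begin with the exponent. For $0<x<P$, let $\Theta_p(x)$ be the probability that planar Brownian motion started at $p-x$ \emph{escapes}, that is, reaches $\re z=-1/2$ before the obstacle $(p+A)\cup\{\re z=p+s\}$. Put $\Theta_p(x)=1$ for $x\ge P$. Then $\theta(p)=\Theta_p(1)$.

\begin{proof}[Proof of Proposition \ref{values}]
The real part, started at $p-1$, reaches $-1/2$ before $p$ with probability $1/P$. Otherwise the path meets $\re z=p$, almost surely off the real axis, and from there it escapes with positive probability. Thus $\theta>1/P$.

The real part reaches $-1/2$ before $p+s$ with probability $(s+1)/B$. This exceeds $\theta$ exactly when $p+A$ is hit inside the strip with positive probability. By Kakutani's theorem \citep[Chapter 8]{MP10}, that happens exactly when $A$ has positive capacity.

For $A=[0,s]$, put $\zeta=z+1/2$. The function $\sin\{\pi\zeta/(2B)\}/\sin\{\pi P/(2B)\}$ maps $\{0<\re\zeta<B\}\setminus[P,B]$ conformally onto the right half-plane minus $[1,\infty)$. Then $(2/\pi)\arcsin$ maps that domain onto the strip with real parts in $(0,1)$. The left sides correspond, so conformal invariance gives \eqref{arccos}.
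\end{proof}

\begin{lemma}\label{exponent}
The function $\Theta_p$ is nondecreasing and concave, and $\theta$ is Lipschitz in $p$. There is $0<\kappa\le(p_--1/2)/2$ such that, for all $p\in[p_-,p_+]$ and with $\theta=\theta(p)$,
\[
P(\theta-\kappa)\ge1+\kappa,\qquad\Theta_p(1-1/M)\le\theta-\kappa,\qquad\Theta_p(j)\le j(\theta-\kappa)\quad(j\ge2).
\]
\end{lemma}

\begin{proof}
Start one Brownian motion at a real point $x_0\in(-1/2,p)$ and another at $x_0+iy$. Let them be mirror images in the line $\operatorname{Im}z=y/2$ until they meet, and equal afterwards. Their real parts agree, and the second cannot touch the real axis before they meet. So the second escapes whenever the first does.

The escape probability is therefore minimal at $y=0$ on the vertical line through $x_0$. Being harmonic near $x_0$, it has nonpositive second derivative along the real axis. Thus $\Theta_p$ is concave on $(0,P)$. It is less than $1$ there and tends to $1$ at $P$. Hence it is strictly increasing on $(0,P]$ and concave on $(0,\infty)$.

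Concavity and nonnegativity give $\Theta_p(2)\le2\theta$. Equality would force $\Theta_p(x)=\theta x$ on $(0,2]$, and by real analyticity on $(0,P)$. This contradicts $\theta>1/P$.

If $p'>p$ and $P'=p'+1/2$, translation and the gambler's ruin formula give $(P/P')\Theta_p(x)\le\Theta_{p'}(x)\le\Theta_p(x)$. So $\theta-1/P$, $\theta-\Theta_p(1-1/M)$ and $\theta-\Theta_p(2)/2$ are positive Lipschitz functions of $p$. Compactness yields $\kappa$, since $\Theta_p(j)\le j\Theta_p(2)/2$ for $j\ge2$.
\end{proof}

For $K\in L_2(-1,1)$, write $F(z)=\int_0^1K(t)t^z\,dt$ for $\re z>-1/2$. The next lemma is used for both the upper and the lower bound.

\begin{lemma}\label{shift}
Let $\|K\|_2\le1$, $0<\varepsilon\le1$ and $\theta=\theta(p)$. Suppose that $|F|\le\varepsilon$ on $p+A$ and $|F(z)|\le\varepsilon|z+2|^{\lceil s\rceil}$ on $\re z=p+s$. Let $q=p+a$ with $a\in A$. Then
\[
|F(q-1)|\le C\varepsilon^{1-\theta},\qquad\text{and}\qquad|F(q-1)|\le C\varepsilon^{1-\theta+\kappa}\ \text{ if }a\ge1/M .
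\]
Moreover, for $|\delta|\le\varepsilon^{\theta-\kappa}$,
\[
\Big|\int K(t)(t+\delta)_+^q\,dt-F(q)-q\delta F(q-1)\Big|\le C|\delta|\varepsilon^{1-\theta+\kappa}.
\]
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem, $F$ lies in the Hardy space $H^2$ of $\re z>-1/2$, and $\int|F(-1/2+iy)|^2dy\le2\pi$. The Poisson integral $Q$ of these squared boundary values satisfies $|F(z)|^2\le Q(z)\le2/(\re z+1/2)$. Since $\log x\le x^2/2$ and $|z+2|>1$, the function
\[
\max\big\{\log|F(z)|-\lceil s\rceil\log|z+2|-Q(z)/2,\ \log\varepsilon\big\}
\]
is continuous and subharmonic, with values in $[\log\varepsilon,0]$. It equals $\log\varepsilon$ on the obstacle. Stop Brownian motion at the obstacle or at $\re z=-1/2+\sigma$, and let $\sigma\downarrow0$. This gives the two-constants bound
\[
|F(p-x)|\le Ce^{1/(P-x)}\varepsilon^{1-\Theta_p(x)}\qquad(0<x<P).
\]

Put $\Lambda=1/(\theta-\kappa)$, so that $1<\Lambda\le P-\kappa$. Let $j$ be an integer with $1\le j<\Lambda$. If $a\ge j$, then $q-j\in p+A$ and $|F(q-j)|\le\varepsilon$. Otherwise the last display applies with $x=j-a$. Lemma \ref{exponent} now gives the two bounds on $F(q-1)$, and also $|F(q-j)|\le C\varepsilon^{1-j(\theta-\kappa)}$ for $j\ge2$.

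Next,
\[
\Big\|(t+\delta)_+^q-\sum_{0\le j<\Lambda}\binom qj\delta^jt^{q-j}1(t>0)\Big\|_{L_2(-1,1)}\le C|\delta|^\Lambda .
\]
Indeed, on $|t|\le2|\delta|$ each term has norm $O(|\delta|^{q+1/2})$. For $t>2|\delta|$ the Taylor remainder is at most $C|\delta|^\Lambda t^{q-\Lambda}$, and $q-\Lambda\ge\kappa-1/2$. For $t<-2|\delta|$ all terms vanish.

Let $y=|\delta|\varepsilon^{\kappa-\theta}\le1$. After integration against $K$, the terms with $j\ge2$ are $O(\varepsilon y^j)$ and the remainder is $O(\varepsilon y^\Lambda)$. All are $O(\varepsilon y)$, as claimed.
\end{proof}

We now construct kernels that nearly attain the bound on $F(p-1)$.

\begin{lemma}\label{kernel}
Let $p_0\in[p_-,p_+]$, $\theta=\theta(p_0)$ and $0<\eta<\kappa$. There are $\gamma\in(0,1/4)$ and, for all small $\varepsilon$, a function $K=K_\varepsilon$ supported in $[-1/4,1/4]$, with $\int K=0$, $\|K\|_2\le1$ and $\|K\|_\infty\le1/\varepsilon$, such that:
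\begin{enumerate}
\item[(i)] if $|p-p_0|\le\gamma$, then $|F|\le\varepsilon$ on $p+A$ and $\int_0^1|K(t)|t^{p+s}dt\le\varepsilon$;
\item[(ii)] $F(q-1)\ge\varepsilon^{1-\theta+\eta}$ for $|q-p_0|\le\gamma$;
\item[(iii)] $F(q-1)\ge-\varepsilon^{1-\theta+\kappa}$ for $p_0-\gamma\le q\le p_0+3/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here $P=p_0+1/2$ and $B=P+s$, and we work in the strip $0<\re\zeta<B$, where $\zeta=z+1/2$. Choose $\sigma\in(0,1/4)$ with $(1-\theta+3\sigma)/(1-2\sigma)<1-\theta+\eta$.

For $0<\gamma_1<\min\{\sigma/3,s/2,(P-1)/4\}$, let $E$ be the closed real $\gamma_1$-neighbourhood of $(P+A)\cap[P,B-2\gamma_1]$. It is a finite union of nondegenerate intervals in $(1,B-\gamma_1]$. Let $\omega(\zeta)$ be the probability of reaching $E$ or the right side of the strip before the left side. A path stopped on leaving the strip is compact, so it misses $P+A$ only if it misses a neighbourhood of that set. We can therefore fix $\gamma_1$ so that $\omega(P-1)\le1-\theta+\sigma$.

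The Green function of the strip with real pole $y$ is $G(\zeta,y)=-\log|\mathcal B_y(\zeta)|$, where
\[
\mathcal B_y(\zeta)=\frac{\sin\{\pi(y-\zeta)/(2B)\}}{\sin\{\pi(y+\zeta)/(2B)\}} .
\]
The factor $\mathcal B_y$ is analytic on the closed strip, has modulus at most one there, and is positive on $[0,y)$. The function $\omega(\zeta)-\re\zeta/B$ is continuous, bounded, nonnegative and superharmonic. It is harmonic off $E$ and vanishes on both sides. By the Riesz decomposition \citep{R95}, it equals $\int G(\zeta,y)\,\mathfrak m(dy)$ for a finite positive measure $\mathfrak m$ on $E$.

Approximate $\mathfrak m$ weakly by measures with equal masses $\mathfrak c$ at finitely many points $y_i\in E$, and put $V(x)=x/B+\mathfrak c\sum_iG(x,y_i)$. The truncations $\min(G,D)$ are continuous on $E\times E$. By Dini's theorem, their $\mathfrak m$-potentials increase uniformly on $E$ to $1-x/B$ as $D\to\infty$. Also $G(P-1,\cdot)$ is continuous on $E$. We can thus fix the approximation, and then $\gamma\le\gamma_1$, so that
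\[
V\ge1-\sigma\ \text{ on }E,\qquad V(x)\le1-\theta+3\sigma\ \text{ for }|x-(P-1)|\le\gamma .
\]

Let $L=\log(1/\varepsilon)/(1-2\sigma)$ and
\[
F_0(\zeta)=\exp(\zeta^2-L\zeta/B)\prod_i\mathcal B_{y_i}(\zeta)^{\lceil\mathfrak cL\rceil}.
\]
Then $|F_0|\le Ce^{-L(1-\sigma)}=o(\varepsilon)$ on $E$. Also $F_0>0$ on $[0,P-\gamma_1)$, and $F_0\ge ce^{-L(1-\theta+3\sigma)}$ within $\gamma$ of $P-1$.

Define $K_0(t)=(2\pi i)^{-1}\int F_0(\zeta)t^{-\zeta-1/2}d\zeta$ for $t>0$, along any vertical line in the closed strip. It is real, and Mellin inversion gives $\int_0^\infty K_0(t)t^{x-1/2}dt=F_0(x)$ for $0<x<B$. Integrating along the two sides gives
\[
|K_0(t)|\le Ct^{-1/2}\min(1,e^{-L}t^{-B}).
\]
Hence $\int_0^1|K_0(t)|t^{x-1/2}dt\le Ce^{-L(1-3\gamma_1/B)}=o(\varepsilon)$ for all $x\ge B-3\gamma_1$.

For $P-1-\gamma\le x\le B-\gamma_1$, restricting $K_0$ to $[\varepsilon^2,1/4]$ changes its transform at $x$ by $O(\varepsilon^{2x}+e^{-L})$. This is $o(\varepsilon)$ on $E$. It is $o(\varepsilon^{1-\theta+\kappa})$ throughout, because $2x\ge3(P-1)/2>1-\theta+\kappa$.

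Extend the restricted function by the constant on $[-1/4,0)$ that makes its integral zero, and divide by $L$ to obtain $K$. The constant is bounded, so $\|K\|_2\le CL^{-1/2}$ and $\|K\|_\infty\le C/(\varepsilon L)$. If $|p-p_0|\le\gamma$ and $a\in A$, then $p+a+1/2$ lies in $E$ or is at least $B-3\gamma_1$, and $p+s+1/2\ge B-3\gamma_1$. This proves (i). Parts (ii) and (iii) follow from the lower bounds on $F_0$ and the choice of $\sigma$.
\end{proof}

Two elementary facts will be used. By (a), Bernstein's inequality gives
\begin{equation}\label{bern}
\P\{|S(K,\pi,w)-ES(K,\pi,w)|>x\}\le C\exp\Big(-\frac{cNw^kx^2}{\|K\|_2^2+\|K\|_\infty x}\Big).
\end{equation}
By (c), for each $0<a\le1/M$ there is $c_a>0$ such that
\begin{equation}\label{gram}
\int_{[-1,1]^k}\{b^T\psi(v)\}^2\nu_{wv}([0,a])f_U(wv)\,dv\ge c_a|b|^2\qquad(0<w\le1).
\end{equation}
Indeed, the weight $\nu_{wv}([0,a])$ lies in $[0,M]$ and has integral at least $\chi(a)$. By compactness, the measure of $\{|b^T\psi|\le t\}$ tends to zero with $t$, uniformly over $|b|=1$.

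\begin{proof}[Proof of Theorem \ref{upper}]
Let $m(x)=E\hat m(x)$. We work on the event that $|\hat m-m|\le N^{-1/4}/2$ at all grid points, and that $|S-ES|\le\varepsilon_j$ for $S=S(K_{\varepsilon_j},\pi,w)$, all $p_0$ in the finite cover, all $j$ and all $\pi\in\Pi$. There are polynomially many conditions, and $Nw^k\varepsilon_j^2\ge N^\eta$. By \eqref{bern}, the event has probability at least $1-\exp(-N^c)$.

\emph{The pilot.} The baseline cancels in $m(x)$, and $|d(u)-d^0|\le\ell$ for $|u|\le w_0$. So $m(x)=0$ for $x\le d^0-2\ell$. For fixed $0<a<\min(1/M,s)$,
\[
g_u(t)\ge t^{p(u)}\{t^a\nu_u([0,a])-Mt^{1/M}-Mt^s\},
\]
and $t^{p(u)}/t^p\to1$ uniformly for $\ell\le t\le1$ and $|u|\le w_0$. With (c), this gives
\[
c_a\ell^{p+a}\le m(x)\le C\ell^p\qquad(2\ell\le x-d^0\le7\ell).
\]
The lower bound is of larger order than $N^{-1/4}$. Therefore $d^0-2\ell<\tilde d\le d^0+3\ell$ and, as $a$ is arbitrary, $\tilde p\to p$ uniformly. For large $N$ we then have $|p(u)-p_0|\le\gamma/2$ for $|u|\le w$. Also $\|\pi_0-d\|_w\le3\ell+Cw^{\min(\alpha,1)}\le\rho_0$ if $e_0$ is small.

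\emph{Linearization.} Assume that $\|\pi_{j-1}-d\|_w\le\rho_{j-1}$. Write $\varepsilon=\varepsilon_j$, $K=K_\varepsilon$ and $S(\pi)=S(K,\pi,w)$. Let $\pi$ be a candidate at step $j$, and put $\delta=\pi-d$. Since $(1+\kappa/2)(\theta+\eta-\kappa)<\theta-3\eta$,
\[
|\delta(u)|\le3\rho_{j-1}\le\varepsilon^{\theta+\eta-\kappa}\le\varepsilon^{\theta\{p(u)\}-\kappa}\qquad(|u|\le w).
\]
By Lemma \ref{kernel}(i), Lemma \ref{shift} applies with $p(u)$ in place of $p$. Splitting the integral at $t=|\delta|$, we see that the remainder in \eqref{model} contributes at most
\[
M\int|K(t)|(t+\delta)_+^{p(u)+s}dt\le C\varepsilon+C|\delta|^{p(u)+s+1/2}\le C\varepsilon ,
\]
by Lemma \ref{exponent}. The baseline contributes nothing, since $\int K=0$. Hence
\begin{equation}\label{lin}
ES(\pi)=\int_{[-1,1]^k}\psi(v)J(wv)\delta(wv)f_U(wv)\,dv+O(\varepsilon),
\end{equation}
where $J(u)=\int\{p(u)+a\}F\{p(u)+a-1\}\,\nu_u(da)$.

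By Lemma \ref{shift} and \eqref{close}, $|J|\le C\varepsilon^{1-\theta-\eta}$. Let $a_0=\min(\gamma/2,1/M)$. Use Lemma \ref{kernel}(ii) for $a\le a_0$, Lemma \ref{kernel}(iii) for $a_0<a\le1/M$, and Lemma \ref{shift} for $a>1/M$. This gives
\begin{equation}\label{slope}
J(u)\ge\tfrac12\varepsilon^{1-\theta+\eta}\nu_u([0,a_0])-C\varepsilon^{1-\theta+\kappa-\eta}.
\end{equation}

\emph{Contraction.} Round the Taylor polynomial of $d$ at $0$ to an element $\pi^*$ of $\Pi$. Then $\|\pi^*-d\|_w\le C(w^\alpha+N^{-1})\le C\varepsilon^\theta$. So $\pi^*$ is a candidate, and $|ES(\pi^*)|\le C\varepsilon^{1-\eta}$ by \eqref{lin}. The definition of $\pi_j$ then gives $|ES(\pi_j)|\le C\varepsilon^{1-\eta}$.

Write $\pi_j(u)-\pi^*(u)=b^T\psi(u/w)$. By \eqref{gram}, \eqref{lin}, \eqref{slope} and $\kappa>2\eta$,
\[
C\varepsilon^{1-\eta}|b|\ge b^T\{ES(\pi_j)-ES(\pi^*)\}\ge c\varepsilon^{1-\theta+\eta}|b|^2-C\varepsilon|b| .
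\]
Thus $|b|\le C\varepsilon^{\theta-2\eta}$, and $\|\pi_j-d\|_w\le\rho_j$ for large $N$. This completes the induction.

Finally, $e_n(\theta-3\eta)\ge r(p_0)-2\eta\ge r(p)-3\eta$, and $w^\alpha=N^{-(1-\eta)r(p_0)}$. By \eqref{close}, for large $N$,
\begin{equation}\label{pilot}
\sup_{|u|\le2N^{-r(p)/\alpha}}|\pi_n(u)-d(u)|\le\rho_n\le N^{-r(p)+3\eta}.
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Write $r=r(p)$, and condition on the first half of the sample, within the event of the preceding proof. Since $A\subset\Z$, for $\ell'/2\le x-d^0\le3\ell'$ we have
\[
m(x)=(x-d^0)^p\{1+O(N^{-c})\}\int\nu_{w_0v}(\{0\})f_U(w_0v)\,dv ,
\]
and the integral is bounded away from zero. As $|\tilde d-d^0|\le3\ell$, it follows that $\check p-p=O(N^{-c})$, with $c$ independent of $\eta$. In particular $a_N\sim\lambda N^{-r}$, and \eqref{pilot} applies to $\delta=\pi-d$ on the new window.

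There is therefore $c_1>0$, independent of $\eta$ and $\lambda$, such that for $\eta<c_1/6$, large $N$ and $|u|\le w$, each of
\[
h,\qquad h^s,\qquad|\delta(u)|/h,\qquad|p(u)-\check p|\log N
\]
is at most $N^{-c_1}$. Take $j_0\ge1/c_1$. Expanding $t^{p(u)-\check p}$ in powers of $\log t$ gives $\int_1^2H(t)t^q\,dt=O(1/N)$ for $q\in p(u)+A$. For such $q$,
\[
\int H(t)(ht+\delta)_+^q\,dt=O(h^q/N)+q\delta h^{q-1}\int_1^2H(t)t^{q-1}dt+O(h^{q-2}\delta^2).
\]
The remainder in \eqref{model} contributes $O(h^{p+s})=O(h^{p-1}a_N)$, and $N^{-c_1}|\delta|=o(a_N)$. Hence
\[
\int H(t)g_u\{ht+\delta(u)\}\,dt=h^{p-1}\big[p\,\nu_u(\{0\})\delta(u)+O(a_N)\big].
\]

Let $b^T\psi(u/w)$ be $\pi$ minus the Taylor polynomial of $d$. It differs from $\delta(u)$ by $O(a_N)$. Also $\psi(0)^Tb=\pi(0)-d^0$ and $|b|=O(N^{-r+3\eta})$. Since $\int H=0$,
\[
E\sum_i\zeta_i=\Gamma b+O(h^{p-1}a_N),\qquad\Gamma=ph^{p-1}\int\psi\psi^T\nu_{wv}(\{0\})f_U(wv)\,dv ,
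\]
where, for large $N$, the implied constant does not depend on $\lambda$. By \eqref{gram}, the eigenvalues of $\Gamma$ are of exact order $h^{p-1}$. Integrating the power terms by parts, and bounding the remainder directly, gives $ET=\Gamma+O(h^{p-1}N^{-c_1})$.

Put $v_N=h^{1-p}(Nw^kh)^{-1/2}$. Since $1/r=2+(2p-1)/(s+1)+k/\alpha$,
\[
v_N\sim a_N\lambda^{-1/(2r)}\ge a_N/\lambda .
\]
The entries of $T$ have standard deviation $O(h^{p-1}v_N/h)$, and $v_N/h=O(h^s)$ for fixed $\lambda$. So $T^{-1}\Gamma=I+O_\P(N^{-c_1})$. With $Z_i=\psi(0)^T\Gamma^{-1}\zeta_i$, taken as zero outside the window, we obtain
\[
\hat d_2-d^0=-\sum_i(Z_i-EZ_i)+O(a_N)+o_\P(v_N).
\]

By (a), the eigenvalues of $\sum E\zeta_i\zeta_i^T$ are of exact order $(Nw^kh)^{-1}$. Hence $\sum EZ_i^2\asymp v_N^2$, with constants free of $\lambda$. Moreover $(EZ_i)^2\le Cw^kh\,EZ_i^2$, $\sum E|\zeta_i|^4\le C(Nw^kh)^{-3}$ and $Nw^kh\to\infty$. Lyapunov's theorem gives a uniform normal limit for the standardized sum. Chebyshev's inequality gives $\hat v^2/\operatorname{var}(\sum Z_i)\to1$ in probability. The standardized bias is $O(a_N/v_N)=O(\lambda)$, and the theorem follows.
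\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\theta=\theta(p)$.

\emph{Two profiles.} Consider functions that vanish for $t\le0$ and are given for $t>0$ by
\[
g^0(t)=\frac{t^p}8\Big\{1+\int_At^a\nu^0(da)\Big\},\qquad g^1(t)=\frac{t^p}8\Big\{1+\int_At^a\nu^1(da)\Big\}+t^pR(t),
\]
\[
R(t)=\re\int t^{s+iy}\,|p+s+2+iy|^{-\lceil s\rceil}\varrho(dy).
\]
Here $\nu^0,\nu^1$ are nonnegative measures of mass at most $1/2$, and $\varrho$ is a complex measure on the line of total variation at most $1/16$. Then $|R(t)|\le t^s/16$ and $|R^{(j)}(t)|\le Ct^{s-j}$ for $j\le\lceil s\rceil$. So $R$ has bounded H\"older norm of order $s$ on $[0,1]$.

We claim that there is $c_*\in(0,1/6]$ such that, whenever $0<\varepsilon\le1$ and $0\le\delta\le c_*\varepsilon^\theta$, some such pair satisfies
\begin{equation}\label{pair}
\|g^0(\cdot+\delta)-g^1\|_{L_2(-1,1)}\le2\varepsilon .
\end{equation}
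The differences $\Delta=g^0(\cdot+\delta)-g^1$ form a convex set. If the claim failed, separation would give $K$ with $\|K\|_2=1$ and $\int K\Delta>\varepsilon$ for every $\Delta$.

Let $\varepsilon'$ be the larger of the maximum of $|F|$ on $p+A$ and the maximum of $|F(z)||z+2|^{-\lceil s\rceil}$ on $\re z=p+s$. Put $\varepsilon''=\max(\varepsilon,\varepsilon')\le1$. Lemma \ref{shift}, applied with $\varepsilon''$, gives $|\int K(t)(t+\delta)_+^qdt-F(q)|\le Cc_*\varepsilon''$ for $q\in p+A$. Therefore
\[
\int K\Delta\le Cc_*\varepsilon''+\frac18\int F(p+a)(\nu^0-\nu^1)(da)-\re\int\frac{F(p+s+iy)}{|p+s+2+iy|^{\lceil s\rceil}}\,\varrho(dy).
\]
Let one of the three measures be a suitable point mass where $\varepsilon'$ is attained, and let the others vanish. The last two terms then sum to $-\varepsilon'/16$. If $Cc_*\le1/16$, we get $\int K\Delta\le\varepsilon/16$, a contradiction.

\emph{Two laws.} Take the uniform design and $\tau\equiv1/4$. Let $\varphi$ be smooth and supported in $[-1,1]^k$, with $0\le\varphi\le\varphi(0)=1$. Put $\delta=c_*\varepsilon^\theta$, $w=\delta^{1/\alpha}$ and
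\[
d_0(u)=1/2-\delta\varphi(u/w),\qquad d_1(u)=1/2 .
\]
Both thresholds satisfy (b). For $|u|>w$, use the profile $t_+^p/8$ in both laws. For $|u|\le w$, round $\delta\varphi(u/w)$ down to a multiple of $\varepsilon$ and use the corresponding pair from \eqref{pair}. Only finitely many pairs occur. Rounding adds $O(\varepsilon)$ to the distance, because $p>1/2$ and so the derivative of $g^0$ is bounded in $L_2$.

Condition (c) holds and the regression functions lie in $[1/4,1/2]$. With either normal errors or binary responses, both laws belong to $\mathcal P_p$. The Kullback--Leibler divergence between the two samples is at most
\[
CNw^k\varepsilon^2\le CN\delta^{1/r(p)} .
\]
Choose $\delta=2cN^{-r(p)}$, with $c$ so small that the total variation distance is at most $\beta/2$. The thresholds at $0$ differ by $\delta$, and Le Cam's two-point argument gives the bound for estimators. An interval with coverage $1-\beta$ contains both thresholds with probability at least $1-3\beta$ under either law. This proves the theorem for subclass (i), and hence for $\mathcal P_p$.

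\emph{A single order at each covariate value.} Let $k\ge1$ and let the responses be binary. Each profile used above is an average of profiles of the form \eqref{cusp}. To see this, let $\nu$ be its measure, of mass $\bar\nu\le1/2$, and put $R=0$ if there is no remainder. Take $t^p\{1/8+R(t)\}/(1-\bar\nu)$ with probability $1-\bar\nu$, and $t^{p+a}/8$ with probability $\nu(da)$. All these amplitudes lie in $[1/16,3/8]$. We can thus write $g_u=\int_0^1g_{u,y}\,dy$, with $g_{u,y}$ of the first kind for $y<1/2$.

Partition $[-1,1]^k$ into cubes of side $1/n$. Attach an independent uniform variable $W$ to each cube. On that cube use the profile $g_{u,y}$, where $y$ is the fractional part of $nu_1+W$. On the $2^k$ cubes that touch the origin use $y=0$ instead.

At least half of each cube has order $p$, with leading coefficient at least $1/8$. Every window $[-w,w]^k$ either lies within the central cubes or has at least a fraction $2^{-k}$ of its volume filled by whole cubes. So (c) holds with $\chi\le1/16$, and every realization belongs to subclass (ii).

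If the $U_i$ fall in distinct noncentral cubes, averaging over the variables $W$ makes the responses independent Bernoulli variables with their original means. For fixed $N$, this event has probability tending to one as $n\to\infty$. For large $n$ we therefore have two mixtures of laws in subclass (ii), whose thresholds at $0$ are $\delta$ apart and whose total variation distance is at most $\beta$. The two-point argument applies to these mixtures and completes the proof.
\end{proof}

\end{document}
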